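\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\title{H\"older continuity of the topological entropy of interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{mytheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cr}{\operatorname{Cr}}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the topological entropy is H\"older continuous in every
  compact real analytic family of interval maps, in particular on the
  space of polynomial interval maps of any given degree. The proof rests
  on distortion estimates which stay uniform when critical points merge,
  split or leave the real line.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $I=[0,1]$ and let $f:I\to I$ be continuous. We write $h(f)$ for the
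topological entropy of $f$ and $\|\cdot\|$ for the supremum norm. For
laps, turning points and other basic notions we refer to \cite{ALM} and
\cite{MS}.

The entropy is lower semicontinuous in the $C^0$ topology \cite{Mi79}.
It is continuous in the $C^1$ topology on maps with a bounded number of
turning points \cite{MT}, \cite{Mi95}, and it is continuous in the
$C^\infty$ topology \cite{Yo87}. Much less is known about its modulus of
continuity. Guckenheimer \cite{Gu} proved H\"older estimates for families
of unimodal maps. In the quadratic family, where the entropy is H\"older
continuous, Dobbs and Mihalache \cite{DM} found the local exponent at
almost every parameter; see also \cite{Ti} for the dependence on the
kneading data. For maps with several critical points, the general results
known to us are those of Yomdin \cite{Yo91} and of Burguet, Liao and Yang
\cite{BLY}. They come from bounds on the local entropy and give
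logarithmic moduli. To our knowledge it has been open whether the entropy
is H\"older continuous even on the space of cubic polynomial maps of $I$.

Our first theorem answers this question for all analytic families.

\begin{mytheorem}\label{thr:A}
  Let $\Lambda\subset\R^k$ be compact and let
  $(\lambda,x)\mapsto f_\lambda(x)$ be real analytic in a neighbourhood
  of $\Lambda\times I$, with $f_\lambda(I)\subset I$ for all
  $\lambda\in\Lambda$. Then $\lambda\mapsto h(f_\lambda)$ is H\"older
  continuous on $\Lambda$.

  In particular, for every $d$ there are $C,\alpha>0$ such that
  $$
  |h(P)-h(Q)|\le C\|P-Q\|^\alpha
  $$
  for all real polynomials $P,Q$ of degree at most $d$ which map $I$
  into itself.
\end{mytheorem}

No assumption is made on the number or the order of the critical points,
on the sign of the Schwarzian derivative, or on the entropy. Thus the
estimate holds across the boundary of the set of maps with zero entropy.

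The theorem does not hold for maps of the circle, because of a well-known
homoclinic bifurcation, compare \cite{MaT}. Let $F:\R\to\R$ be an
analytic lift of a circle map of degree one with a fixed point $z$, where
$DF(z)>1$. Suppose that $F$ has exactly two critical points $c<c'$ in
$(z,z+1)$, both turning points, that $F(x)>x$ on $(z,c']$, and that
$F(c)=z+1$. To get such a map, take a smooth one with quadratic critical
points, approximate $F(x)-x$ by a trigonometric polynomial, and add a
small constant to restore the last equality. Every orbit in $(z,z+1]$
enters the invariant interval $[c',z+1]$, on which $F$ is increasing.
Hence all orbits converge to fixed points and the entropy is zero.

For small $\epsilon>0$ the map $F+\epsilon$ has a repelling fixed point
$z_\epsilon<z$ close to $z$. Put $J=[z_\epsilon,z_\epsilon+\epsilon]$.
After $O(|\log\epsilon|)$ iterates the image of $J$ contains
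$[z_\epsilon,c]$, and after one more it contains both $J$ and $J+1$. So
the entropy of the perturbed circle map is at least a constant times
$1/|\log\epsilon|$.

Theorem~\ref{thr:A} follows from a local statement about finitely smooth
maps. The \emph{order} of a critical point $c$ of $f$ is the least $j$
with $D^jf(c)\ne0$. Critical points in $\partial I$ are allowed. Our main
theorem is the following.

\begin{mytheorem}\label{thr:B}
  Let $d\ge2$ and $r=2d-1$. Let $f:I\to I$ be a $C^r$ map all of whose
  critical points have order at most $d$. Then there are a neighbourhood
  $\Fc$ of $f$ in $C^r(I,I)$ and constants $C,\alpha>0$ such that
  $$
  h(\tilde g)\ge h(g)-C\|\tilde g-g\|^\alpha
  $$
  for every $g\in\Fc$ and every continuous map $\tilde g:I\to I$.

  In particular, $|h(g_1)-h(g_2)|\le C\|g_1-g_2\|^\alpha$ for all
  $g_1,g_2\in\Fc$.
\end{mytheorem}

This is a quantitative form of lower semicontinuity, uniform in $g$.
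There is no opposite inequality for merely continuous $\tilde g$, since
one can insert small horseshoes near a fixed point. The full $C^{2d-1}$
smoothness is needed only in Lemma~\ref{lm:crit}. We do not determine the
best exponent $\alpha$.

\section{Idea of the proofs and discussion}
\label{sec:idea}

We use three classical facts about the entropy. Proofs can be found in
\cite{ALM}, Chapter 4. An \emph{$l$-horseshoe} of a map is a collection
of $l\ge2$ nondegenerate compact intervals with disjoint interiors such
that the image of each contains all of them. A \emph{piecewise monotone}
map is a continuous map with finitely many laps, strictly monotone on
each.

\begin{itemize}
\item[(E1)] (Misiurewicz \cite{Mi79}.) Let $g$ be a continuous interval
  map. If $g^k$ has an $l$-horseshoe, then $h(g)\ge\frac1k\log l$. If
  $h(g)>0$, then $h(g)$ is the supremum of these numbers, and $g$ has
  periodic orbits of arbitrarily large period.
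\item[(E2)] (Misiurewicz and Szlenk \cite{MSz}.) A map with $m$ laps has
  entropy at most $\log m$. A continuous piecewise linear map with slopes
  $\pm s$, where $s\ge1$, has entropy $\log s$.
\item[(E3)] (Parry \cite{Pa}, Milnor and Thurston \cite{MT}.) Let
  $g:I\to I$ be piecewise monotone with $h(g)=\log s>0$. Then there are a
  continuous non-decreasing surjection $\pi:I\to I$ and a continuous
  piecewise linear map $\Phi:I\to I$ with slopes $\pm s$ such that
  $\pi\circ g=\Phi\circ\pi$.
\end{itemize}

First let us see how the two theorems are related.

\begin{proof}[Proof of Theorem~\ref{thr:A}]
  Let $\lambda_0\in\Lambda$. If $f_{\lambda_0}$ is constant, the nearby
  maps are contractions and have zero entropy. Otherwise $f_{\lambda_0}$
  has finitely many critical points, each of finite order, and
  Theorem~\ref{thr:B} applies to it. The map $\lambda\mapsto f_\lambda$
  is continuous in every $C^r$ norm and locally Lipschitz in the supremum
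  norm. Hence $h(f_\lambda)$ is H\"older continuous near $\lambda_0$, and
  the compactness of $\Lambda$ gives the first statement. The polynomials
  of degree at most $d$ which map $I$ into itself form a compact subset
  of $\R^{d+1}$, so the second statement is a special case.
\end{proof}

The plan for Theorem~\ref{thr:B} is to pass to the coordinate $\pi$ of
(E3). In this coordinate $g$ is uniformly expanding, and we show that a
perturbation of size $\kappa$ lowers the entropy by at most a power of
$\kappa$. What remains is to compare sizes in the two coordinates, that
is, to prove a H\"older estimate for $\pi$. The trivial bound
$|Dg^k|\le\|Dg\|^k$ only leads to an exponent proportional to $h(g)$, and
this degenerates as $h(g)\to0$. The main point is therefore to control
maps with small positive entropy.

Such maps are many times renormalizable. A \emph{cycle} of period $p$ is
a collection $K$ of nondegenerate compact intervals
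$K_0,\ldots,K_{p-1}\subset I$ with disjoint interiors such that
$g(K_i)=K_{i+1}$, the indices being taken modulo $p$. We also write $K$
for the union of these intervals. A \emph{tower} of height $n$ is a
sequence of cycles $K^0,\ldots,K^n$ such that $K^j$ has period $2^j$ and
$K_0^{j+1}\subset K_0^j$ for $j<n$.

\begin{lemma}\label{lm:tower}
  Let $g:I\to I$ be piecewise monotone and let $x$ be a periodic point of
  period $q\ge2^{n+1}$. If $n\ge1$, assume that $2^nh(g)<\log2$. Then $g$
  has a tower of height $n$ with $x\in K_0^n$.
\end{lemma}

This lemma is of a classical kind, compare \cite{LMPY}. We prove it in
the Appendix.

So a map with entropy about $1/p$ has a cycle of period about $p$. We
will show that derivatives along this cycle grow at an exponential rate
of order $1/p$, up to a factor polynomial in $p$. This is
Theorem~\ref{thr:der}. Its constants are the same for all $g\in\Fc$, and
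this makes the H\"older exponent independent of $h(g)$.

For a single map such estimates belong to the theory of real bounds
\cite{MS}, \cite{SV}. There the constants depend on the form of the map
near its critical points, and they are not uniform near a map with a
degenerate critical point. For instance, $x^3+\lambda x$ has no real
critical point when $\lambda>0$, and its Schwarzian derivative at $0$
equals $6/\lambda$. Degenerate critical points cannot be excluded from
Theorem~\ref{thr:A}. The family $1-ax^4$ contains a map at the end of a
period doubling cascade, and among the nearby quartic polynomials some
have one real critical point and some have three.

The way around this difficulty is due to Kozlovski \cite{Ko}, who used it
to study periodic attractors. He showed that the large positive values of
the Schwarzian derivative are confined to boundedly many \emph{critical
intervals}, on each of which the map is under control at the scale of
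that interval. An orbit of essentially disjoint intervals meets the
scales of the critical intervals only a bounded number of times. In
Section~\ref{sec:cr} we give a version of this idea in finite smoothness.
In \cite{Ko} the critical intervals are built from the non-real critical
points of a polynomial normal form. Here we use the intervals on which
the Schwarzian derivative is positive. In Section~\ref{sec:cycles} we
derive the estimates for cycles, and in Section~\ref{sec:proof} we prove
Theorem~\ref{thr:B}.

\section{Cross-ratio estimates near degenerate critical points}
\label{sec:cr}

From now on $f$ is as in Theorem~\ref{thr:B} and $g\in\Fc$. The letter
$C$ denotes positive constants which depend only on $f$ and $\Fc$ and may
change from line to line. For an interval $T$, we write $2T$ for the
concentric interval of twice the length.

Put $\hat I=[-1,2]$. Extend $f$ to a $C^r$ map $\hat I\to\R$ which has no
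critical points outside $I$ and maps both endpoints of $\hat I$ outside
$\hat I$. To do this, use the Taylor polynomials of degree $r$ near the
endpoints of $I$ and then continue monotonically. Extend $g-f$ by its
Taylor polynomials of degree $r$ at $0$ and $1$. This defines an
extension of $g$ which depends continuously on $g$ in the $C^r$ norm. We
take $\Fc$ bounded and so small that
\begin{equation}\label{eq:proper}
  g(\partial\hat I)\cap\hat I=\emptyset
  \qquad\mbox{for all }g\in\Fc.
\end{equation}
The neighbourhood $\Fc$ will be decreased in the next two lemmas and then
kept fixed.

\begin{lemma}\label{lm:markov}
  For every nondegenerate interval $T\subset\hat I$, every
  $x\in2T\cap\hat I$ and $i=1,2$ we have
  $$
  |D^ig(x)|\le C\,\frac{|g(T)|}{|T|^i}.
  $$
\end{lemma}

\begin{proof}
  At each point of $\hat I$ one of $Df,\ldots,D^df$ is non-zero. By
  compactness we can choose $\delta\in(0,1)$ and $\Fc$ so that for every
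  interval $T$ with $|T|\le\delta$ there is $j\in\{1,\ldots,d\}$ with
  $|D^jg|\ge\delta$ on $T$ for all $g\in\Fc$. Taking the $j$-th divided
  difference of $g$ at equally spaced points of $T$, we get
  $$
  |T|^j\le C|g(T)|.
  $$
  This proves the lemma when $i\ge j$.

  Let $i<j$ and let $Q$ be the Taylor polynomial of $g$ of degree $j-1$
  at $x$. On $T$ we have $|g-Q|\le C|T|^j$, so $|Q(T)|\le C|g(T)|$. All
  norms on the space of polynomials of degree less than $d$, taken modulo
  constants, are equivalent. After rescaling $T$ this gives
  $$
  |D^ig(x)|=|D^iQ(x)|\le C|Q(T)|/|T|^i\le C|g(T)|/|T|^i.
  $$
  Finally, if $|T|>\delta$, then $|g(T)|$ is bounded below and the
  estimate is trivial.
\end{proof}

The Schwarzian derivative of $g$ is
$Sg=D^3g/Dg-\frac32(D^2g/Dg)^2$. Where $Dg\ne0$ it can be written as
\begin{equation}\label{eq:phi}
  Sg=-2\,\frac{D^2\varphi}{\varphi},\qquad\varphi=|Dg|^{-1/2}.
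\end{equation}

\begin{lemma}[Critical intervals]\label{lm:crit}
  For every $g\in\Fc$ there is a set $Z\subset\hat I$ with at most $C$
  elements which contains $\partial\hat I$ and all critical points of
  $g$, and has the following property. On each component $E$ of
  $\hat I\setminus Z$, either $Sg<0$ or
  \begin{equation}\label{eq:nonlin}
    \left|\frac{D^2g}{Dg}\right|\le\frac C{|E|}.
  \end{equation}
\end{lemma}

\begin{proof}
  Put $W_g=2\,Dg\,D^3g-3(D^2g)^2$. This function is of class $C^{2d-4}$
  and has the sign of $Sg$. Let $c$ be a critical point of $f$ of order
  $j$, so that $Df(x)=a(x-c)^{j-1}+o(|x-c|^{j-1})$ with $a\neq0$. Then
  $$
  W_f(x)=-a^2(j^2-1)(x-c)^{2j-4}+o(|x-c|^{2j-4}),
  $$
  and hence $D^{2j-4}W_f(c)\ne0$. So we can choose disjoint closed
  neighbourhoods $U_c$ of the critical points of $f$, and decrease $\Fc$,
  so that $D^{2j-4}W_g$ and $D^jg$ do not vanish on the interval $U_c$,
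  while $|Dg|\ge1/C$ outside these intervals. By Rolle's theorem, $W_g$
  has at most $2j-4$ zeros in $U_c$ and $Dg$ has at most $j-1$.

  Let $Z$ consist of these zeros and of the endpoints of $\hat I$ and of
  all the $U_c$. Inequality (\ref{eq:nonlin}) is clear for the components
  outside the intervals $U_c$. On any other component $E$, the function
  $Sg$ has constant sign. Suppose that it is positive.

  By (\ref{eq:phi}), the positive function $\varphi$ is concave on $E$.
  Let $x_0$ be the midpoint of $E$ and let $E'$ be the middle half of
  $E$. Concavity gives $\varphi\le2\varphi(x_0)$ on $E$ and
  $\varphi\ge\varphi(x_0)/2$ on $E'$. In other words,
  $$
  |Dg|\ge\tfrac14|Dg(x_0)|\ \mbox{ on }E,\qquad
  |Dg|\le4|Dg(x_0)|\ \mbox{ on }E'.
  $$
  Now apply Lemma~\ref{lm:markov} to $E'$. For $x\in E$ we get
  $$
  |D^2g(x)|\le C\,\frac{|g(E')|}{|E'|^2}
  \le C\,\frac{|Dg(x_0)|}{|E|}\le C\,\frac{|Dg(x)|}{|E|}.\qedhere
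  $$
\end{proof}

In particular, the number of laps of $g|_I$ is bounded by a constant
$m\ge2$ which does not depend on $g\in\Fc$.

Let $J$ be a nondegenerate interval in the interior of an interval $T$,
and let $L$ and $R$ be the components of $T\setminus J$. We use the
cross-ratio
$$
\Cr(T,J)=\frac{|L|\,|R|}{|L\cup J|\,|J\cup R|}
=\left(1+\frac{|T|\,|J|}{|L|\,|R|}\right)^{-1}.
$$
A diffeomorphism with negative Schwarzian derivative does not increase
it, see \cite{MS}, Section IV.1. The \emph{multiplicity} of a finite
sequence of intervals is the largest number of its terms which have a
common point.

\begin{lemma}\label{lm:cr}
  Suppose that the intervals $T,g(T),\ldots,g^{n-1}(T)$ lie in
  $\hat I\setminus Z$ and have multiplicity at most $4$. Then $g^n|_T$ is
  a diffeomorphism, and for all $J'\subset T'\subset T$ we have
  $$
  \Cr(g^n(T'),g^n(J'))\le C\,\Cr(T',J').
  $$
\end{lemma}

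\begin{proof}
  Each $g^k(T)$ with $k<n$ lies in a component $E$ of
  $\hat I\setminus Z$. If $Sg<0$ on $E$, the corresponding step does not
  increase the cross-ratio. Otherwise, by (\ref{eq:nonlin}), the
  derivative $|Dg|$ varies on $g^k(T)$ by a factor of at most
  $\exp(C|g^k(T)|/|E|)$. Then the cross-ratio is multiplied by at most
  the square of this factor. For each $E$, the sum of the numbers
  $|g^k(T)|/|E|$ over the intervals contained in $E$ is at most $4$. The
  number of components $E$ is bounded, so the lemma follows.
\end{proof}

\section{Uniform estimates for cycles of intervals}
\label{sec:cycles}

A \emph{chain} is a sequence $T_0,\ldots,T_n$ of nondegenerate compact
subintervals of $\hat I$ in which $T_k$ is a component of
$g^{-1}(T_{k+1})$ for $k<n$. By (\ref{eq:proper}), the endpoints of $T_k$
are mapped to endpoints of $T_{k+1}$. We say that $J$ has \emph{space
$\tau$} in $T$ if both components of $T\setminus J$ have length at least
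$\tau|J|$.

For $C^\infty$ maps, the first half of the next proof recovers a case of
the uniform pullback theorem of \cite{Ko}.

\begin{proposition}\label{pr:chain}
  Let $\{J_k\}_{k=0}^n$ and $\{T_k\}_{k=0}^n$ be chains with
  $J_k\subset T_k$ and $T_n=2J_n$. Suppose that $T_0,\ldots,T_{n-1}$ have
  multiplicity at most $4$. Then for $0\le i\le j\le n$ and $x\in J_i$,
  $$
  |Dg^{j-i}(x)|\le C\,\frac{|J_j|}{|J_i|}.
  $$
\end{proposition}

\begin{proof}
  Call a time $k<n$ \emph{exceptional} if $T_k$ meets $Z$. There are at
  most $C$ exceptional times. If none of the times $i,\ldots,j-1$ is
  exceptional, we say that they form a \emph{regular stretch}. In this
  case $g^{j-i}$ maps $T_i$ diffeomorphically onto $T_j$ and maps $J_i$
  onto $J_j$, and Lemma~\ref{lm:cr} applies to it.

  We first show that there is $\tau_0>0$, depending only on $f$ and
  $\Fc$, such that every $J_k$ has space $\tau_0$ in $T_k$.

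  Suppose that $J_j$ has space $\tau$ in $T_j$ at the end of a regular
  stretch. Lemma~\ref{lm:cr} gives
  $$
  \Cr(T_i,J_i)\ge C^{-1}\left(\frac\tau{1+\tau}\right)^2.
  $$
  For either component $L$ of $T_i\setminus J_i$ we have
  $\Cr(T_i,J_i)\le|L|/|J_i|$. So the right hand side is a lower bound for
  the space of $J_i$ in $T_i$.

  Now let $k$ be exceptional and suppose that $J_{k+1}$ has space $\tau$
  in $T_{k+1}$. Let $L$ be a component of $T_k\setminus J_k$. One
  endpoint of $L$ is mapped to $\partial T_{k+1}$ and the other to
  $\partial J_{k+1}$, so $|g(L)|\ge\tau|J_{k+1}|$. Hence
  $|g(L\cup J_k)|\le(1+1/\tau)|g(L)|$. Lemma~\ref{lm:markov}, applied to
  $L\cup J_k$, gives
  $$
  |g(L)|\le C\,|L|\,\frac{|g(L\cup J_k)|}{|J_k|}
  \le C\,(1+1/\tau)\,\frac{|L|}{|J_k|}\,|g(L)|.
  $$
  Thus $J_k$ has space $C^{-1}\tau/(1+\tau)$ in $T_k$. Any time can be
  reached from $n$ by boundedly many steps of these two kinds, and so
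  $\tau_0$ exists.

  Next we estimate the derivative. At an exceptional time,
  Lemma~\ref{lm:markov} gives $|Dg|\le C|J_{k+1}|/|J_k|$ on $J_k$. It is
  therefore enough to prove the proposition for a regular stretch.

  Put $\psi=g^{j-i}$ and let $x$ be an interior point of $J_i$. Let $J'$
  be the longer of the two parts into which $x$ divides $J_i$. Let $L$ be
  the component of $T_i\setminus J_i$ adjacent to $J'$, and let $R$ be a
  short interval adjacent to $J'$ at $x$. Apply Lemma~\ref{lm:cr} to
  $J'\subset L\cup J'\cup R$, divide by $|R|$, and let $|R|\to0$. We get
  $$
  \frac{|\psi(L)|}{|\psi(L\cup J')|}\cdot\frac{|D\psi(x)|}{|\psi(J')|}
  \le\frac C{|J'|}.
  $$
  The first factor is at least $\tau_0/(1+\tau_0)$. Since
  $|\psi(J')|\le|J_j|$ and $|J'|\ge|J_i|/2$, the estimate follows.
\end{proof}

To apply this to cycles we use the standard device of starting from the
shortest interval, as in \cite{MS}.

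\begin{proposition}\label{pr:cycle}
  There is $B\ge2$ with the following property. For every $g\in\Fc$ and
  every cycle $K$ of $g$ of period $p$ there are numbers
  $w_i\in[\,|K_i|,3\,]$, indexed modulo $p$, such that for $x\in K_i$ and
  $k\ge0$,
  \begin{align}
    |Dg^k(x)|&\le B^{1+k/p}\,\frac{w_{i+k}}{w_i},\label{eq:w1}\\
    |D^2g(x)|&\le B\,\frac{w_{i+1}}{w_i^2}.\label{eq:w2}
  \end{align}
\end{proposition}

\begin{proof}
  Relabel the cycle so that $K_0$ is a shortest interval. Put $J_p=K_0$
  and $T_p=2K_0$. Let $\{J_k\}_{k=0}^p$ and $\{T_k\}_{k=0}^p$ be the
  chains with $K_k\subset J_k\subset T_k$.

  By the choice of $K_0$, the interval $T_p$ contains no other interval
  of the cycle. If $K_i\subset T_k$, then
  $K_{i+p-k}=g^{p-k}(K_i)\subset T_p$, and so $i\equiv k$ modulo $p$.
  Thus $K_k$ is the only interval of the cycle contained in $T_k$.
  Consequently, if $y\in T_k$, then either $K_k$ contains $y$, or it is
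  the nearest interval of the cycle lying strictly on one side of $y$.
  Hence $T_0,\ldots,T_{p-1}$ have multiplicity at most $4$, and
  Proposition~\ref{pr:chain} applies.

  Put $w_i=|J_i|$ for $0\le i<p$. Note that $|J_p|=|K_0|\le w_0$. Cut an
  orbit segment of length $k$ starting in $K_i$ at the times when the
  index is divisible by $p$. This gives at most $2+k/p$ pieces. Applying
  Proposition~\ref{pr:chain} to each of them, we obtain (\ref{eq:w1}).
  Inequality (\ref{eq:w2}) is Lemma~\ref{lm:markov} for the interval
  $J_i$.
\end{proof}

\begin{lemma}\label{lm:child}
  Let $K$ and $K'$ be cycles of periods $p$ and $2p$ with
  $K_0'\subset K_0$. If $K'$ contains a critical point of $g$, then
  $|K_j'|\ge|K_j|/C$ for all $j$.
\end{lemma}

\begin{proof}
  We have $K_j'\subset K_j$ for all $j$. Let $w_j$ be the numbers given
  by Proposition~\ref{pr:cycle} for $K$, and let $K_i'$ contain a
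  critical point. By (\ref{eq:w2}),
  $|Dg|\le B|K_i'|\,w_{i+1}/w_i^2$ on $K_i'$. Applying (\ref{eq:w1}) to
  the next $2p-1$ iterates, we get
  $$
  |Dg^{2p}|\le B^4\,|K_i'|/w_i\quad\mbox{on }K_i'.
  $$
  Since $g^{2p}$ maps $K_i'$ onto itself, it follows that
  $|K_i'|\ge B^{-4}w_i$.

  Any $K_j'$ is mapped onto $K_i'$ by an iterate $g^k$ with $k<2p$. So
  (\ref{eq:w1}) gives $|K_i'|\le B^3|K_j'|\,w_i/w_j$. Therefore
  $|K_j'|\ge B^{-7}w_j\ge B^{-7}|K_j|$.
\end{proof}

\begin{theorem}\label{thr:der}
  There are constants $B\ge2$ and $a>0$ with the following property. Let
  $g\in\Fc$ have a tower $K^0,\ldots,K^n$ such that $K^n$ contains a
  critical point of $g$, and put $p=2^n$. Then
  $$
  |Dg^k(x)|\le(2p)^a\,B^{k/p}
  \qquad\mbox{for all }x\in K^n,\ k\ge0.
  $$
\end{theorem}

\begin{proof}
  Every cycle of the tower contains a critical point. In particular
  $|K_0^0|=|g(K_0^0)|\le C|K_0^0|^2$, so $|K_0^0|\ge1/C$. By
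  Lemma~\ref{lm:child} and induction, $|K_i^n|\ge C^{-n-1}$ for all $i$.
  The numbers $w_i$ of the cycle $K^n$ therefore satisfy
  $w_{i+k}/w_i\le3C^{n+1}$. Since $2p=2^{n+1}$, the theorem follows from
  (\ref{eq:w1}).
\end{proof}

\section{Proof of Theorem \ref{thr:B}}
\label{sec:proof}

Let $g\in\Fc$. If $h(g)=0$ there is nothing to prove, so assume that
$h(g)=\log s>0$. Let $\pi$ and $\Phi$ be given by (E3). Let $n\ge0$ be
the least integer with $2^nh(g)\ge\frac12\log2$, and put $p=2^n$. If
$n\ge1$, then $s^p<2$. If $n=0$, then $s\le m$ by (E2). In both cases
\begin{equation}\label{eq:sp}
  \sqrt2\le s^p\le m.
\end{equation}

By (E1) and (E2), the map $\Phi$ has a periodic point $y$ of some period
$q\ge2p$. The fibre $\pi^{-1}(y)$ is a compact interval, possibly a
point, which $g^q$ maps into itself. So it contains a fixed point $x$ of
$g^q$. This point has period $q$, and $\pi$ is injective on its orbit.
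Lemma~\ref{lm:tower} gives a tower of height $n$ with $x\in K_0^n$. From
now on we write $K=K^n$.

The interval $K_0$ contains $x$ and $g^p(x)$, so $|\pi(K_0)|>0$. For an
interval $H\subset I$ put
$$
\nu(H)=\frac{|\pi(H)|}{|\pi(K_0)|}.
$$
Then $\nu(g(H))\le s\,\nu(H)$. If $g$ is monotone on $H$, then $\Phi$ is
monotone on $\pi(H)$, and equality holds. Two consequences follow. First,
$\nu(K_i)\le m$ for all $i$ by (\ref{eq:sp}). Second, $K$ contains a
turning point of $g$, since otherwise $\nu(K_0)=s^p\nu(K_0)$. Hence
Theorem~\ref{thr:der} applies, and
\begin{equation}\label{eq:der}
  |Dg^k|\le A\,B^{k/p}\ \mbox{ on }K,\qquad\mbox{where }A=(2p)^a.
\end{equation}

We can now prove the H\"older estimate for $\pi$ on the cycle.

\begin{proposition}\label{pr:holder}
  There is $\gamma>0$, independent of $g$, such that every interval $H$
  contained in one of the intervals $K_i$ satisfies
  $$
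  \nu(H)\le C\,(A^2|H|)^\gamma.
  $$
\end{proposition}

\begin{proof}
  We may assume that $H$ is compact and $\nu(H)>0$. Define intervals
  $H_k$ inductively, starting from $H_0=H$. If $H_k$ has no turning point
  in its interior, put $H_{k+1}=g(H_k)$. Otherwise call $k$ a
  \emph{cutting time}. In this case the turning points divide $H_k$ into
  at most $m$ pieces, and we let $H_{k+1}$ be the image of a piece with
  the largest value of $\nu$.

  Let $t(k)$ be the number of cutting times smaller than $k$. Each $H_k$
  lies in an interval of the cycle, so
  \begin{equation}\label{eq:nu}
    s^k\,m^{-t(k)}\,\nu(H)\le\nu(H_k)\le m.
  \end{equation}
  In particular, $\liminf t(k)/k>0$.

  \medskip\noindent
  \underline{Claim.} The lengths $|H_k|$ do not tend to zero.

  Let $k$ and $k+l$ be consecutive cutting times. The piece chosen at
  time $k$ has a turning point $c$ as an endpoint. So $H_{k+l}$ has
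  $g^l(c)$ as an endpoint, and it has a turning point $c'$ in its
  interior. Therefore
  $$
  0<|g^l(c)-c'|\le|H_{k+l}|.
  $$
  For bounded $l$ there are only finitely many such distances. If
  $|H_k|\to0$, then the gaps between consecutive cutting times tend to
  infinity, and so $t(k)/k\to0$. This contradiction proves the claim.
  \medskip

  Let $C_2\ge1$ be a bound for $|D^2g|$ on $\Fc$. At a cutting time we
  have $|H_{k+1}|\le C_2|H_k|^2$. Between cutting times we use
  (\ref{eq:der}). Thus, if $\rho>0$ and $|H_j|\le\rho$ for all $j<k$,
  then
  $$
  |H_k|\le A\,B^{k/p}\,(C_2A\rho)^{t(k)}\,|H|.
  $$
  Put $b=2\log_2B$. By (\ref{eq:sp}) and (\ref{eq:nu}),
  $$
  B^{k/p}=\bigl(2^{k/(2p)}\bigr)^b\le s^{kb}
  \le\left(\frac{m^{t(k)+1}}{\nu(H)}\right)^b.
  $$
  Choose $\rho=(2C_2Am^b)^{-1}$. Then the condition $|H_j|\le\rho$ for
  all $j<k$ implies
  \begin{equation}\label{eq:len}
    |H_k|\le2^{-t(k)}\,A\left(\frac m{\nu(H)}\right)^b|H|.
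  \end{equation}

  Suppose that $A\,(m/\nu(H))^b|H|\le\rho$. By induction, $|H_k|\le\rho$
  and (\ref{eq:len}) hold for all $k$. Since $t(k)\to\infty$, this
  contradicts the claim. Hence $A\,(m/\nu(H))^b|H|>\rho$, which is the
  required inequality with $\gamma=1/b$.
\end{proof}

The next lemma concerns only maps of constant slope. Its proof is a
growth estimate of the kind used for hyperbolic systems with
singularities, see \cite{CM}. We combine it with a choice of scale which
makes the constants independent of the positions of the turning points.

\begin{lemma}\label{lm:pl}
  For every integer $M\ge2$ there are $\beta,\kappa_0>0$ with the
  following property. Let $\Psi:[0,1]\to[0,1]$ be a continuous piecewise
  linear map with at most $M$ laps and with slopes $\pm\sigma$, where
  $\sigma\ge4$. Let $X$ be a compact interval, let $\varpi:X\to[0,1]$ be
  a continuous non-decreasing surjection, and let $G:X\to X$ be
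  continuous. If
  $$
  \|\varpi\circ G-\Psi\circ\varpi\|\le\kappa
  $$
  for some $\kappa\in(0,\kappa_0]$, then
  $h(G)\ge\log\sigma-28\kappa^\beta$.
\end{lemma}

\begin{proof}
  Put $\beta=M^{-2}$ and $\eta=14\kappa^\beta$. Choose $\kappa_0$ so that
  $\eta\le1/8$ for $\kappa\le\kappa_0$.

  Consider the numbers $\rho_j=\kappa^{1-j\beta}$, $0\le j\le M^2$. There
  are fewer than $M^2$ distances between pairs of turning points of
  $\Psi$. So one of the intervals $(\rho_j,\rho_{j+1}]$ contains none of
  them. Denote this interval by $(\rho,R\,]$. Then
  $$
  \kappa\le\rho,\qquad R\le1,\qquad14\rho/R=\eta\le1/8.
  $$
  The turning points split into clusters of diameter at most $\rho$ whose
  mutual distances are greater than $R$. Cover each cluster by a
  concentric open interval of length $2\rho$, which we call a \emph{gap}.
  Different gaps are at distance at least $R/2$ from each other.

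  Let $Y\subset[0,1]$ be a compact interval and put $v=2+2|Y|/R$. The
  interval $Y$ meets at most $v-1$ gaps. After removing them we are left
  with at most $v$ components $Y_i$, of total length at least
  $|Y|-2\rho v$. The map $\Psi$ is affine on each $Y_i$. Shorten
  $\Psi(Y_i)$ by $2\kappa$ at both ends. If the remaining compact
  interval is longer than $16\rho$, call it the \emph{child} of $Y$
  coming from $Y_i$.

  Put $w(Y)=|Y|-16\rho$. If $Y_i$ gives no child, then
  $\sigma|Y_i|-20\rho\le0$. Summing over the children $Y'$ of $Y$ and
  using $\sigma\ge4$, we get
  \begin{align*}
    \sum_{Y'}w(Y')
    &\ge\sum_i(\sigma|Y_i|-20\rho)
    \ge\sigma|Y|-v(2\sigma\rho+20\rho)\\
    &\ge\sigma(|Y|-7\rho v)
    =\sigma\bigl((1-\eta)|Y|-14\rho\bigr)\\
    &\ge\sigma(1-\eta)\,w(Y).
  \end{align*}
  A \emph{line} of length $k$ is a sequence
  $Y^0,\hat Y^0,Y^1,\ldots,\hat Y^{k-1},Y^k$, where $Y^0=[0,1]$ and
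  $Y^{j+1}$ is the child of $Y^j$ coming from the component $\hat Y^j$.
  Since $w\le1$, the number of lines of length $k$ is at least
  $(\sigma(1-\eta))^k(1-16\rho)$, and $1-16\rho>0$.

  Take such a line. The interval $G(\varpi^{-1}(\hat Y^j))$ contains
  points whose images under $\varpi$ are within $\kappa$ of the two
  endpoints of $\Psi(\hat Y^j)$. These images lie outside $Y^{j+1}$, on
  opposite sides of it. Hence
  $$
  G(\varpi^{-1}(\hat Y^j))\supset\varpi^{-1}(Y^{j+1}).
  $$
  It follows that there is a point $u\in X$ with
  $\varpi(G^j(u))\in\hat Y^j$ for $0\le j<k$.

  At the first step where two different lines disagree, they use
  different components of the same interval. These components are at
  least $2\rho$ apart. By the uniform continuity of $\varpi$, the points
  $u$ form a $(k,\delta)$-separated set for $G$, with $\delta>0$
  independent of $k$. Thus
  $h(G)\ge\log\sigma+\log(1-\eta)\ge\log\sigma-2\eta$.
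\end{proof}

Now let $\tilde g:I\to I$ be continuous and put
$\epsilon=\|\tilde g-g\|$. We may assume that $\epsilon>0$. Since
$h(g)\le\log m$, it is enough to consider $\epsilon$ smaller than a
constant which depends only on $f$ and $\Fc$.

The cycle $K$ need not be invariant under $\tilde g$, so we truncate. For
$u\in K_i$, let $g_i(u)$ be the point of $K_{i+1}$ nearest to
$\tilde g(u)$. Then $g_i:K_i\to K_{i+1}$ is continuous and
$|g_i-g|\le\epsilon$ on $K_i$. Put
$$
G=g_{4p-1}\circ\cdots\circ g_1\circ g_0:K_0\to K_0,
$$
with indices taken modulo $p$.

If $H\subset K_i$ is an interval and $g_i(H)$ is nondegenerate, then
$g_i(H)=\tilde g(H)\cap K_{i+1}$. By induction,
$G^k(H)\subset\tilde g^{4pk}(H)$ whenever $G^k(H)$ is nondegenerate. So
every horseshoe of $G^k$ is a horseshoe of $\tilde g^{4pk}$, and (E1)
gives
\begin{equation}\label{eq:trunc}
  h(G)\le4p\,h(\tilde g).
\end{equation}

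Identify $\pi(K_0)$ with $[0,1]$ by an increasing affine map. Let
$\varpi$ be the restriction of $\pi$ to $K_0$, and let $\Psi$ be the
restriction of $\Phi^{4p}$ to $\pi(K_0)$. The slopes of $\Psi$ are
$\pm s^{4p}$, and $s^{4p}\ge4$ by (\ref{eq:sp}).

To count the laps of $\Psi$, let $e_i$ be the number of turning points of
$g$ in the interior of $K_i$. Then $\sum_{i<p}e_i\le m$, so $g^p|_{K_0}$
has at most $\prod_{i<p}(1+e_i)\le2^m$ laps. Each lap of $g^{4p}|_{K_0}$
projects to an interval on which $\Psi$ is monotone. Hence $\Psi$ has at
most $M=16^m$ laps.

By Proposition~\ref{pr:holder},
$$
|\pi\circ g_i-\Phi\circ\pi|\le C\,(A^2\epsilon)^\gamma\,|\pi(K_0)|
\quad\mbox{on }K_i.
$$
The map $\Phi$ is Lipschitz with constant $s$, and $s^{4p}\le m^4$.
Adding up the errors of the $4p$ steps, we get
$$
\|\varpi\circ G-\Psi\circ\varpi\|
\le4p\,m^4\,C\,(A^2\epsilon)^\gamma\le C_1\,p^{a_1}\epsilon^\gamma,
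$$
where $a_1=1+2a\gamma$ and $C_1$ do not depend on $g$ or $\tilde g$.

Put $\alpha_1=\gamma/(2a_1)$. There are two cases.

If $p>\epsilon^{-\alpha_1}$, then $n\ge1$, and so
$h(g)<(\log2)/p<\epsilon^{\alpha_1}$. Hence
$h(\tilde g)\ge0\ge h(g)-\epsilon^{\alpha_1}$.

If $p\le\epsilon^{-\alpha_1}$, then the hypothesis of Lemma~\ref{lm:pl}
holds with $\kappa=C_1\epsilon^{\gamma/2}$, which is at most $\kappa_0$
for small $\epsilon$. Together with (\ref{eq:trunc}), the lemma gives
$$
4p\,h(\tilde g)\ge h(G)\ge4p\,h(g)-28\kappa^\beta.
$$
Hence $h(\tilde g)\ge h(g)-C\epsilon^{\beta\gamma/2}$.

This proves the first statement of Theorem~\ref{thr:B} with
$\alpha=\min\{\alpha_1,\beta\gamma/2\}$. The second statement follows by
applying the first to the pairs $(g_1,g_2)$ and $(g_2,g_1)$.
\hfill$\Box$

\section{Appendix}
\label{sec:appendix}

Here we prove Lemma~\ref{lm:tower}. In this section $[u,v]$ denotes the
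closed interval with endpoints $u$ and $v$, in either order. The
inductive step is the following statement.

\begin{lemma}\label{lm:two}
  Let $F$ be a continuous map of a compact interval $X$ into itself with
  $h(F)<\frac12\log2$. Let $P$ be a periodic orbit of period at least
  $3$. Then there are nondegenerate compact intervals $X_-,X_+\subset X$
  with disjoint interiors such that $F(X_-)=X_+$, $F(X_+)=X_-$ and
  $P\subset X_-\cup X_+$.
\end{lemma}

\begin{proof}
  By (E1), the map $G=F^2$ has no horseshoe. Let $a$ be the largest point
  of $P$ with $F(a)>a$, and let $b$ be the next point of $P$ to the
  right. Then $F(a)\ge b$ and $F(b)\le a$. So $F$ has a fixed point
  $z\in(a,b)$.

  \medskip\noindent
  \underline{Claim 1.} Every point of $P$ is mapped to the other side of
  $z$.

  Call $y\in P$ \emph{bad} if a preimage of $z$ under $F$ lies strictly
  between $y$ and the interval $[a,b]$. The points $a$ and $b$ are not
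  bad, and they change sides. By the intermediate value theorem, every
  point of $P$ which is not bad changes sides too. So it is enough to
  show that there are no bad points.

  Suppose that $y_k$ is the first bad point in the orbit
  $y_0=b,\ y_1=F(b),\ldots$, so that $k\ge1$. Let $u$ be a preimage of
  $z$ between $y_k$ and $[a,b]$. Put $y'=y_{k-2}$ if $k\ge2$, and $y'=a$
  if $k=1$. The point $y'$ is on the same side of $z$ as $y_k$ and is not
  bad. So it lies strictly between $z$ and $u$.

  Both $F([z,y'])$ and $F([y',u])$ contain $[z,F(y')]$, which contains
  $[z,y_{k-1}]$. Moreover, $F([z,y_{k-1}])\supset[z,y_k]\supset[z,u]$.
  Thus $[z,y']$ and $[y',u]$ form a horseshoe of $G$. This contradiction
  proves the claim.
  \medskip

  Let $P_-$ and $P_+$ be the parts of $P$ to the left and to the right of
  $z$, and let $H_-$ and $H_+$ be their convex hulls. By Claim 1, each of
  $P_-$ and $P_+$ is a periodic orbit of $G$ with at least two points. In
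  particular $G(a)<a$ and $G(b)>b$. Let $z_-$ and $z_+$ be the smallest
  and the largest fixed points of $G$ in $(a,b)$.

  \medskip\noindent
  \underline{Claim 2.} All the intervals $G^k(H_-)$ lie to the left of
  $z_-$, and all the intervals $G^k(H_+)$ lie to the right of $z_+$.

  By symmetry it is enough to consider $H_-$. If $G(y)<z_-$ for all
  $y<z_-$, there is nothing to prove. Suppose otherwise. Since $G(y)<y$
  for $a\le y<z_-$, there is $u<a$ such that $G(u)=z_-$ and $G<z_-$ on
  $(u,z_-)$.

  If $G(y)\le u$ for some $y\in(u,z_-)$, then $[u,y]$ and $[y,z_-]$ form
  a horseshoe of $G$. Hence $G$ maps $(u,z_-)$ into itself. This interval
  contains $a$, so it contains $P_-$ and $H_-$. The claim follows.
  \medskip

  Let $X_\pm$ be the closure of the increasing union
  $\bigcup_{k\ge0}G^k(H_\pm)$. Then $G(X_\pm)=X_\pm$, and by Claim 2 the
  two intervals have disjoint interiors. Since $F(H_\pm)\supset H_\mp$,
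  we have $F(X_\pm)\supset X_\mp$. Therefore
  $$
  X_\pm=F(F(X_\pm))\supset F(X_\mp)\supset X_\pm,
  $$
  and so $F(X_\mp)=X_\pm$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:tower}]
  Let $H$ be the convex hull of the orbit of $x$. The closure of the
  increasing union $\bigcup_{k\ge0}g^k(H)$ is a cycle $K^0$ of period one
  which contains $x$.

  Suppose that $j<n$ and that $K^j$ has been constructed with
  $x\in K_0^j$. Let $F$ be the restriction of $g^{2^j}$ to $K_0^j$. Then
  $h(F)\le2^{n-1}h(g)<\frac12\log2$. The period of $x$ under $F$ is at
  least $q/2^j\ge4$. So Lemma~\ref{lm:two} applies. Denote the two
  intervals it gives by $X'$ and $X''$, where $x\in X'$, and put
  $K_i^{j+1}=g^i(X')$ for $0\le i<2^{j+1}$.

  The map $g$ sends no nondegenerate interval to a point, so these
  intervals are nondegenerate. For $i<2^j$, the interval $K_i^j$ contains
  the two intervals $g^i(X')$ and $g^i(X'')$. If their interiors met,
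  then their images $X''$ and $X'$ under $g^{2^j-i}$ would share a
  nondegenerate interval, which is false. Hence $K^{j+1}$ is a cycle of
  period $2^{j+1}$ with $x\in K_0^{j+1}\subset K_0^j$. This completes the
  induction.
\end{proof}

\end{document}
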